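# The least dense special Lagrangian cone in ℂ³, and the CR Willmore conjecture in genus at least two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed minimal Legendrian surface in $S^5$ of area less than $8\pi$ is a great sphere or the hexagonal torus. Hence the Harvey–Lawson cone is the only singular special Lagrangian cone in $\mathbb C^3$ of density less than 2. This proves the least-area conjecture of Bernstein and Bhattacharya in a stronger form. We also prove their CR Willmore conjecture in every genus $g\ge2$, with the larger bound $8\pi$.

## 1. Introduction

For a Legendrian immersion $X:\Sigma\to S^5\subset\mathbb C^3$ of a closed surface, put
$$E(X)=\int_\Sigma\Big(1+\tfrac18|H|^2\Big)\,dA,$$
where $H$ is the trace of the second fundamental form. The functional introduced by Wang [W] is $E-2\pi\chi(\Sigma)$. The energy $E$ is invariant under the CR automorphisms of $S^5$ ([W], [BB, Theorem 1.3]).

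The *hexagonal torus*
$$T_{\rm hex}=\{|z_1|=|z_2|=|z_3|=3^{-1/2},\ z_1z_2z_3>0\}$$
is minimal and Legendrian, with area $4\pi^2/\sqrt3\approx7.26\pi$. The cone over it is the Harvey–Lawson cone [HL], of density $\pi/\sqrt3$. Wang conjectured that $T_{\rm hex}$ minimizes $E$ among Legendrian tori. Bernstein and Bhattacharya [BB, Conjectures 1.5 and 1.6] extended this as follows.

* **CR Willmore conjecture.** A Legendrian surface of positive genus has $E\ge4\pi^2/\sqrt3$.
* **Least-area conjecture.** A minimal Legendrian surface of positive genus has area at least $4\pi^2/\sqrt3$, with equality only for $T_{\rm hex}$.

The second conjecture says that the Harvey–Lawson cone is the least dense singularity of a special Lagrangian threefold.

**Previous results.** Bernstein and Bhattacharya proved that $E>4\pi$ in positive genus. They also proved both conjectures for tori conformal to $T_{\rm hex}$. The proof of the Lagrangian Montiel–Urbano conjecture by Wang, Xie and Zhao [WXZ] gives both conjectures for surfaces invariant under multiplication by $e^{2\pi i/3}$. The theorem of Ni and Wang [NW] on the Willmore conjecture in $S^n$ gives area at least $2\pi^2\approx6.28\pi$ for minimal tori. Haskins [H] bounded the area of a minimal Legendrian torus from below linearly in its spectral genus.

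**New results.** We assume no symmetry and no condition on the conformal type.

**Theorem A.** *A minimal Legendrian immersion of a closed surface into $S^5$ with area less than $8\pi$ is an embedding. Its image is a great sphere or a unitary image of $T_{\rm hex}$.*

**Corollary.** *Let $T$ be a special Lagrangian integral current in $\mathbb C^3$ or in a Calabi–Yau threefold. Let $x\in\operatorname{spt}T\setminus\operatorname{spt}\partial T$ have density $\Theta<2$. Then one of the following holds.*

1. *$\Theta=1$, and $x$ is a smooth point.*
2. *$\Theta=\pi/\sqrt3$, and $x$ is an isolated singularity whose unique tangent cone is a unitary image of the Harvey–Lawson cone.*

The threshold 2 is optimal, as a union of two planes shows.

**Theorem B.** *Let $X$ be a Legendrian immersion of a closed connected oriented surface of genus $g$. Then $E(X)\ge8\pi$ if $g\ge2$, and $E(X)\ge6\pi$ if $g=1$.*

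**Theorem C.** *A minimal Legendrian torus whose normalized spectral curve (§5) has genus $g_S$ satisfies*
$$\operatorname{Area}\ge\max\{\pi(g_S+4),\ 2\pi\lfloor g_S^2/16\rfloor\}.$$

Thus the least-area conjecture holds in full, and the CR Willmore conjecture holds in genus at least two. We do **not** prove Wang's conjecture for non-minimal tori. For these we obtain $6\pi$ instead of $4\pi^2/\sqrt3$.

**Method.** Theorem B rests on a topological fact: an embedded Legendrian surface of genus at least two has four points on a complex line. This is an analogue of Pannwitz's theorem on quadrisecants of knots [P]. An inequality of Li–Yau type [LY] then charges $2\pi$ to each of the four points.

For minimal tori we use the spectral curve, in the tradition of [Hi, Sh, M]. We combine it with the quaternionic Plücker inequality of Ferus, Leschke, Pedit and Pinkall [FLPP], in a version with monodromy (compare [BLPP]). We prove the forms of these tools that we need. The new step is to apply the inequality to solutions that vanish on an entire period lattice.

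## 2. Two inequalities of Li–Yau type

Write $\langle z,w\rangle=\sum z_j\bar w_j$. Part (a) of the next lemma is in [BB].

**Lemma 1.** *Let $X$ be a Legendrian immersion of a closed surface.*

*(a) If a point has $k$ preimages, then $E(X)\ge4\pi k$.*

*(b) If a complex affine line meeting the open unit ball has $k$ preimages, then $E(X)\ge2\pi k$.*

*Proof.* An orthonormal tangent frame together with $X$ is a unitary basis of $\mathbb C^3$. Also $H=i\,dX(\eta)$ for a tangent field $\eta$. So for a unit vector $v$, the function $f=\langle X,v\rangle$ satisfies
$$\Delta f=-2f+i\,\eta\cdot\nabla f,\qquad |f|^2+|\nabla f|^2=1 .$$

(a) Put $w=1-f$ and $\nabla f/w=a+ib$, with $a,b$ real. Then $|a|^2+|b|^2=1+2\operatorname{Re}(f/w)$, so
$$\Delta\log|w|=-1+\eta\cdot b+2|b|^2\ge-1-\tfrac18|H|^2 .$$
At distance $r$ from a preimage of $v$ we have $w=r^2/2+O(r^3)$. Integrate outside small discs about these points. Each disc contributes flux $4\pi$.

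(b) Automorphisms of the ball preserve complex lines and $E$, so we may assume the line is $\mathbb Cv$. Put $u=1-|f|^2$ and $\bar f\nabla f=a+ib$. Then $|a|^2+|b|^2=|f|^2u$, so
$$\Delta\log u=-2+\frac{2\eta\cdot b}{u}+\frac{4|b|^2}{u^2}\ge-2-\tfrac14|H|^2 .$$
Near a preimage of the line, $u=r^2+O(r^3)$. Integration gives $4\pi k\le2E$. ∎

## 3. Collinear points, and the proof of Theorem B

**Proposition 2.** *Let $\Sigma\subset S^5$ be an embedded closed connected oriented Legendrian surface of genus $g$. If $g\ge1$, some complex affine line contains three points of $\Sigma$. If $g\ge2$, some complex affine line contains four.*

Theorem B follows. For a non-injective immersion use Lemma 1(a). For an embedding use Proposition 2 and Lemma 1(b).

*Proof.* Write $\chi=2-2g$. Let $\xi\to\Sigma$ be the bundle with fibres $\xi_p=p^\perp=T_p\Sigma\oplus iT_p\Sigma$, oriented by this splitting. Let $N$ be the complement of the diagonal in $\Sigma\times\Sigma$. Define
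$$G:N\to\xi,\qquad G(p,q)=\Pi_p(q)=\frac{q-\langle q,p\rangle p}{1-\langle q,p\rangle}\in\xi_p .$$

The map $\Pi_p$ is holomorphic in $q$, and its fibres are punctured complex lines through $p$. Since $\langle q-p,q\rangle\ne0$, its differential restricts to a complex isomorphism $q^\perp\to p^\perp$. So $G$ is an immersion, and multiplication by $i$ identifies its oriented normal bundle $\nu$ with $\mathrm{pr}_2^*T\Sigma$.

For $q=\exp_p x$ we have, uniformly in $p$,
$$1-\langle q,p\rangle=\tfrac12|x|^2+O(|x|^3),\qquad \Pi_p(q)=\frac{2x}{|x|^2}+R(x),\tag{1}$$
with $R=O(1)$ and $dR=O(|x|^{-1})$. In particular $G$ is proper.

*Step 1. The set of collinear triples of distinct points is compact.*

Suppose two points $p,q$ of such a triple approach each other. Their line meets $S^5$ in a circle of radius $\varrho=|\langle q-p,p\rangle|/|q-p|$. By (1), $\varrho\to0$, so all three points come together.

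In an angular coordinate on this circle,
$$1-\langle q,p\rangle=\varrho^2\big(1-e^{i(\theta_q-\theta_p)}\big).$$
By (1) the argument of this number tends to zero. Hence $\theta_q-\theta_p\to\pi$ modulo $2\pi$. This cannot hold for all three pairs.

It follows that the double locus of $G$ is compact.

*Step 2. Let $\Pi:\Sigma\setminus\{p\}\to\xi_p$ be a self-transverse immersion that is $C^1$-close to $\Pi_p$ and equal to it outside a compact set. Then the signed number of ordered pairs $q\ne r$ with $\Pi(q)=\Pi(r)$ is $2-\chi$.*

Fix $0\ne e\in T_p\Sigma$ and intersect $\Pi$ with $\Pi+tie$ for $t>0$. By (1), the end of $\Pi$ is the graph of a bounded map over a neighbourhood of infinity in the real plane $T_p\Sigma$. So the intersections stay in a fixed compact set, and there are none for large $t$. The intersection number is therefore zero.

For small $t$, this number is the signed count of ordered double points plus the number of zeros of the normal section defined by $ie$. Near $p$, that section corresponds to a vector field homotopic to the pullback of $e$ by inversion. This field has index 2 at $p$. So the section has $\chi-2$ zeros on $\Sigma\setminus\{p\}$, counted with sign. This proves Step 2.

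If no three points are collinear, then $\Pi_p$ is injective and Step 2 gives $\chi=2$. This proves the first assertion.

*Step 3.* Suppose no four points are collinear. Then $G$ has no triple points. Make $G$ self-transverse by a $C^1$-small, compactly supported perturbation that keeps $G(p,q)$ in $\xi_p$. Because $G$ is a proper immersion, a small enough perturbation has compact double locus and no triple points.

The double locus
$$Z=\{(p,q):G(p,q)=G(p,r)\text{ for some }r\ne q\}$$
is now a closed embedded surface in $N$. It has an involution $\iota(p,q)=(p,r)$, and its normal bundle is $\iota^*\nu$. This orients $Z$. The involution preserves the orientation because $\nu$ has even rank.

In $H^2(\Sigma\times\Sigma;\mathbb R)$, let $c$ be dual to $Z$, let $\delta$ be dual to the diagonal, and let $u_i=\mathrm{pr}_i^*[\mathrm{pt}]$. Then
$$\delta^2=\chi,\qquad \delta u_i=u_1u_2=1,\qquad u_i^2=0 .$$
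The double point formula (see [He]), obtained by intersecting $G$ with a small push-off, reads
$$c|_N=G^*G_!(1)-e(\nu).$$
The first term is a multiple of $u_1$, since $\xi$ retracts onto $\Sigma$. The Euler class is $e(\nu)=\chi u_2$. The kernel of restriction to $N$ is spanned by $\delta$. Therefore $c=a\delta+bu_1-\chi u_2$ for some $a,b$.

Step 2 gives $cu_1=2-\chi$, so $a=2$. Since $Z$ misses the diagonal, $c\delta=0$, so $b=-\chi$. Thus
$$c=2\delta-\chi(u_1+u_2),\qquad c^2=2\chi(\chi-2).$$
On the other hand $Z$ is embedded, so $c^2$ is its normal Euler number:
$$c^2=\int_Z\iota^*e(\nu)=\int_Ze(\nu)=\chi\,cu_2=-\chi(\chi-2).$$
Hence $\chi(\chi-2)=0$, that is, $g\le1$. ∎

## 4. Minimal tori and a Wronskian inequality

Let $X$ be a minimal Legendrian immersion and $z=x+iy$ a conformal coordinate. Put $V=|X_z|^2$ and $Q=\langle X_{zz},X_{\bar z}\rangle$. The metric is $2V|dz|^2$, and the frame $(X,X_z/\sqrt V,X_{\bar z}/\sqrt V)$ is unitary. The structure equations are
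$$X_{z\bar z}=-VX,\quad X_{zz}=\frac{V_z}{V}X_z+\frac QVX_{\bar z},\quad X_{\bar z\bar z}=\frac{V_{\bar z}}{V}X_{\bar z}-\frac{\bar Q}{V}X_z .\tag{2}$$
Their compatibility conditions are $Q_{\bar z}=0$ and $(\log V)_{z\bar z}=|Q|^2V^{-2}-V$.

In §§4–7 the surface is a torus $\mathbb C/\Lambda$. Then $Q$ is constant, and integration shows $Q\neq0$. Rescale $z$ so that $Q=-1$. The function $V$ is real analytic, and
$$(\log V)_{z\bar z}=V^{-2}-V,\qquad \operatorname{Area}=2\int V\,dx\,dy=2\int V^{-2}\,dx\,dy.\tag{3}$$

Put $q=1/V$. Let $\mathcal D$ be the space of solutions $\varphi=(\varphi_1,\varphi_2)$ on $\mathbb C$ of the Dirac system
$$\partial\varphi_1=-q\varphi_2,\qquad\bar\partial\varphi_2=q\varphi_1 .$$
It is invariant under translation by $\Lambda$. It is also invariant under the antilinear map $j\varphi=(\bar\varphi_2,-\bar\varphi_1)$. Since $j^2=-1$, finite-dimensional $j$-invariant subspaces have even complex dimension.

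Put $u_k=\bar\partial^k\varphi_1$ and $v_k=\partial^k\varphi_2$. Then $\bar\partial u_k=u_{k+1}$ and $\partial v_k=v_{k+1}$. For $k\ge1$ the system gives
$$\begin{aligned}\partial u_k&=-q^2u_{k-1}+(\text{a combination of }v_0,u_0,\dots,u_{k-2}),\\ \bar\partial v_k&=(\text{a combination of }u_0,v_0,\dots,v_{k-1}).\end{aligned}\tag{4}$$
So $\varphi$ vanishes to order at least $k$ at a point exactly when $u_i=v_i=0$ there for all $i<k$.

The next lemma is the case of the quaternionic Plücker inequality that we need.

**Lemma 3.** *Let $\mathcal H\subset\mathcal D$ have complex dimension $2n$ and be invariant under $\Lambda$ and $j$. Suppose it has a basis vanishing at $z_0$ to orders at least $m_1,\dots,m_{2n}$. Then*
$$\operatorname{Area}\ge\pi\Big(\sum m_i-n(n-1)\Big).$$

*Proof.* Let $\tau(z)$ be the determinant of the $2n$ functionals $u_i,v_i$ ($i<n$) on this basis. It vanishes at $z_0$ to order at least $\sum m_i-n(n-1)$.

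We first show that $\tau\not\equiv0$. Let $r_k$ be the rank of $\{u_i,v_i:i<k\}$ on $\mathcal H$. It is even, because the kernel is $j$-invariant. Choose a disc on which $r_0,\dots,r_n$ are constant. If $r_n<2n$, then $r_k=r_{k+1}$ for some $k<n$. By (4), the vector $(u_i,v_i)_{i<k}$ then satisfies a closed linear first-order system on the disc. Some nonzero $\varphi\in\mathcal H$ makes this vector vanish at one point. It follows that $\varphi$ vanishes on the disc, which contradicts analyticity.

Where $\tau\ne0$, there are smooth functions $\alpha_i,\beta_i$ such that on $\mathcal H$
$$u_n=\sum_{i<n}(\alpha_iu_i+\beta_iv_i),\qquad v_n=\sum_{i<n}(\bar\alpha_iv_i-\bar\beta_iu_i).$$
The second identity follows from the first by applying $j$. Differentiating the determinant gives $\bar\partial\tau=\alpha_{n-1}\tau$. Now apply $\partial$ to the first identity and compare coefficients of $u_{n-1}$, using (4). This gives $-q^2=\partial\alpha_{n-1}-|\beta_{n-1}|^2$. Hence
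$$\partial\bar\partial\log|\tau|=|\beta_{n-1}|^2-q^2\ge-q^2 .$$

So, after locally adding a smooth function, $\log|\tau|$ is subharmonic. This holds across the zeros of $\tau$ as well, where it equals $-\infty$. Therefore $4\partial\bar\partial\log|\tau|+4q^2$ is a positive measure, with an atom of mass at least $2\pi\operatorname{ord}_{z_0}\tau$ at $z_0$.

Translation by a lattice vector multiplies $\tau$ by a nonzero constant. So $\log|\tau|$ is the sum of a periodic function and a linear one. The measure thus descends to the torus, with total mass $4\int q^2=2\operatorname{Area}$. ∎

Let $\mathcal S$ be the space of solutions of $\psi_{z\bar z}+V\psi=0$ on $\mathbb C$, and put
$$A=\partial^3-\frac{V_{zz}}{V}\,\partial .$$
For $\psi\in\mathcal S$, set $\varphi_1=\psi_z/V$ and $\varphi_2=-\psi_{zz}+V_z\psi_z/V$. By (3), $\varphi\in\mathcal D$. Moreover
$$\psi=-V^{-1}\bar\partial(V\varphi_1),\qquad A\psi=-V^{-1}\partial(V\varphi_2).\tag{5}$$
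In particular $\psi\mapsto\varphi$ is injective.

**Lemma 4.** *Let $U\subset\mathcal S$ be a $\Lambda$-invariant subspace of finite dimension $m$. Suppose $\psi=A\psi=0$ on $z_0+\Lambda$ for all $\psi\in U$. Put $n_0=\lceil m/2\rceil$.*

*(a) We have $\operatorname{Area}\ge2\pi(n_0-1)$.*

*(b) If $U$ is also invariant under $A$ and its complex conjugate operator $\bar A$, then $\operatorname{Area}\ge2\pi\lfloor n_0^2/4\rfloor$.*

*Proof.* Let $\mathcal H$ be the sum of the image of $U$ in $\mathcal D$ and its image under $j$. It has dimension $2n$ with $n\ge n_0$. Let $F_k\subset\mathcal H$ consist of the elements vanishing at $z_0$ to order at least $k$. Then $\dim F_k/F_{k+1}\le2$.

(a) The conditions $\bar\partial(V\varphi_1)(z_0)=0$ and $\partial(V\varphi_2)(z_0)=0$ are exchanged by $j$. By (5) they hold on all of $\mathcal H$, so $F_1=F_2$. Hence $\mathcal H$ has a basis with vanishing orders at least $0,0,2,2,3,3,\dots,n,n$. Lemma 3 gives $\operatorname{Area}\ge\pi(2n-2)$.

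(b) Now $\bar A^k\psi(z_0)=A^{k+1}\psi(z_0)=0$ for all $k\ge0$. By (5), these two conditions are exchanged by $j$, and they express $u_{3k+1}$ and $v_{3k+1}$ through lower-order terms. So $F_{3k+1}=F_{3k+2}$. Hence there is a basis with orders at least $i+\lceil i/2\rceil$ for $0\le i<n$, each occurring twice. Apply Lemma 3, using $\sum_{i<n}\lceil i/2\rceil=\lfloor n^2/4\rfloor$. ∎

## 5. The spectral curve

For $\lambda\in\mathbb C^*$, let $\mathcal V_\lambda\subset\mathcal S$ be the solution space of
$$\psi_{z\bar z}=-V\psi,\quad\psi_{zz}=\frac{V_z}V\psi_z-\frac\lambda V\psi_{\bar z},\quad\psi_{\bar z\bar z}=\frac{V_{\bar z}}V\psi_{\bar z}+\frac1{\lambda V}\psi_z .\tag{6}$$
This system is compatible by (3). So the spaces $\mathcal V_\lambda$ form a holomorphic rank-three bundle over $\mathbb C^*$, trivialized by the 1-jet at any point. The lattice acts by commuting translation operators $T_\gamma(\lambda)$. The following facts are checked directly.

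1. On $\mathcal V_\lambda$ we have $A=\lambda$ and $\bar A=-\lambda^{-1}$.
2. Complex conjugation maps $\mathcal V_\lambda$ to $\mathcal V_{-1/\bar\lambda}$.
3. For $\psi\in\mathcal V_\lambda$ and $\psi'\in\mathcal V_{-\lambda}$, the expression $\psi\psi'+(\psi_z\psi'_{\bar z}+\psi_{\bar z}\psi'_z)/V$ is constant. It defines a nondegenerate $\Lambda$-invariant pairing.
4. The components of $X$ span $\mathcal V_1$, and those of $\bar X$ span $\mathcal V_{-1}$. So $T_\gamma(\pm1)=\mathrm{id}$.

Let $V_0$ be the mean of $V$. By (3) it is also the mean of $V^{-2}$.

**Lemma 5.** *For large $|\zeta|$ there is a holomorphic family of nowhere vanishing $\psi_\zeta\in\mathcal V_{\zeta^3}$ with $T_\gamma\psi_\zeta=e^{b\gamma+a\bar\gamma}\psi_\zeta$, where*
$$b=\zeta+O(1),\qquad a=-V_0\zeta^{-1}+O(\zeta^{-2}).$$
*Uniformly in $z$,*
$$\partial\psi_\zeta/\psi_\zeta=\zeta+O(1),\qquad\bar\partial\psi_\zeta/\psi_\zeta=-V\zeta^{-1}+O(\zeta^{-2}).\tag{7}$$

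*Proof.* Put $t=1/\zeta$ and $\Psi=(\psi,\ \psi_z/\zeta,\ -\zeta\psi_{\bar z}/V)^T$. System (6) becomes $(\partial-C)\Psi=0=(\bar\partial+tB)\Psi$. These two operators commute. The matrix $C$ is periodic with first row $(0,\zeta,0)$, and
$$B=\begin{pmatrix}0&0&V\\V&0&0\\0&V^{-2}&0\end{pmatrix}.$$
The mean $B_0$ of $B$ has the simple eigenvalue $V_0$, with eigenvector $(1,1,1)^T$.

We seek periodic solutions of
$$\bar\partial w+t(\alpha+B)w=0 .\tag{8}$$
Write $w=c+w'$, with $c$ constant and $w'$ of mean zero. On Hölder spaces of mean-zero functions, $\bar\partial$ has a bounded inverse. So for small $t$ and bounded $\alpha$, a Neumann series solves the mean-zero part of (8) uniquely. The solution is $w'=O(t)c$, holomorphic in $(t,\alpha)$.

For $t\ne0$ the remaining equation has the form $(\alpha+B_0+O(t))c=0$. The implicit function theorem gives a holomorphic $\alpha(t)=-V_0+O(t)$ for which the solution space of (8) is a line. This line is spanned by a holomorphic family $w=(1,1,1)^T+O(t)$.

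The operator $\partial-C$ preserves this line, so $(\partial-C)w=-bw$ for a scalar $b$. Taking the mean of the first component gives $b=\zeta+O(1)$. With $a=t\alpha$, the function $\Psi=e^{bz+a\bar z}w$ solves both equations and has the stated properties. ∎

Fix $0\ne\gamma_0\in\Lambda$. By Lemma 5, the three eigenvalues of $T_{\gamma_0}(\lambda)$ have distinct moduli far out along a generic ray. So they are distinct outside a discrete set of $\lambda$.

Let $\lambda:S^\circ\to\mathbb C^*$ be the normalization of the eigenvalue curve. It is a three-sheeted branched cover. The eigenlines extend to a holomorphic line subbundle $L$, with $L_P\subset\mathcal V_{\lambda(P)}$. Each $T_\gamma$ acts on $L_P$ by a scalar $\mu_\gamma(P)$, holomorphic in $P$.

Over large $|\lambda|$, Lemma 5 identifies $S^\circ$ with a punctured disc, with $\lambda=\zeta^3$. In particular $S^\circ$ is connected. Fact 2 gives an antiholomorphic involution $\rho$ with
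$$\lambda\circ\rho=-1/\bar\lambda,\qquad L_{\rho P}=\overline{L_P}.$$
So $S^\circ$ has the same form near $\lambda=0$. Adding points $\infty_+$ over $\infty$ and $\infty_-$ over $0$ gives a compact Riemann surface $S$, the *normalized spectral curve*. Let $g_S$ be its genus. By Riemann–Hurwitz, the total branching of $\lambda$ on $S^\circ$ is $2g_S$.

Fact 3 gives a holomorphic involution $\sigma$ with $\lambda\circ\sigma=-\lambda$. Its fixed points are exactly $\infty_\pm$. Therefore
$$g_S=2\,\mathrm{genus}(S/\sigma).\tag{9}$$

Fix $z_0\in\mathbb C$. For $0\ne\psi\in L_P$ put
$$f_1(P)=\frac{\psi_z(z_0)}{\psi(z_0)},\qquad f_2(P)=\frac{\psi_{\bar z}(z_0)}{\psi(z_0)}.$$
By (7) and the symmetry $\rho$, these are meromorphic functions on $S$. The orders of $(1,f_1,f_2)$ are $(0,-1,1)$ at $\infty_+$ and $(0,1,-1)$ at $\infty_-$.

Let $D$ be the zero divisor on $S^\circ$ of the evaluation map $L\to\mathbb C$, $\psi\mapsto\psi(z_0)$. By Lemma 5 it is finite. Let $d$ be its degree.

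**Lemma 6.** *We have $d\ge g_S$. If $d=g_S$, then $1,f_1,f_2$ is a basis of $\lambda_*\mathcal O(D)$ over $\mathbb C^*$. Moreover, the lines $L_P$ over $\lambda$ span $\mathcal V_\lambda$ for all but finitely many $\lambda$.*

*Proof.* Choose a generator $\psi_P$ of $L$ over the preimage of a small disc in $\mathbb C^*$. Let $P_1,P_2,P_3$ be the points over $\lambda$, and define
$$W(\lambda)=\det\big(\psi_{P_i},\partial\psi_{P_i},\bar\partial\psi_{P_i}\big)^2\big|_{z_0},\qquad R(\lambda)=\prod_i\psi_{P_i}(z_0).$$
Both are holomorphic. The function $W$ is the discriminant of three elements of the free module $\lambda_*\mathcal O_S$. So its order at a point is the total branching over that point plus $2k$. Here $k\ge0$ is the order of the determinant expressing the three elements in a basis.

The quotient $W/R^2=\det(1,f_1(P_i),f_2(P_i))^2$ is a rational function of $\lambda$. By (7) and $\rho$, it has finite nonzero limits at $0$ and $\infty$. Counting its zeros and poles gives
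$$2d=2g_S+2\sum k .$$
This proves the first two assertions. It also shows that $W$ has finitely many zeros in total, which is the third. ∎

## 6. Proof of Theorem C

Call $\lambda$ *exceptional* if $\lambda=\pm1$ or if the lines over $\lambda$ fail to span $\mathcal V_\lambda$. The exceptional values are finite in number, include the branch values in $\mathbb C^*$, and do not depend on $z_0$.

Call $z_0$ *generic* if $D$ has no point over an exceptional value. This excludes only the zeros of finitely many nonzero real-analytic functions. So the generic points form an open dense set.

**Proposition 7.** *For generic $z_0$,*
$$\operatorname{Area}\ge2\pi\big(\lceil d/2\rceil+2\big)\quad\text{and}\quad\operatorname{Area}\ge2\pi\lfloor d^2/16\rfloor .$$

Since $d\ge g_S$, this proves Theorem C.

*Proof.* We construct two spaces of solutions vanishing on $z_0+\Lambda$.

*Solutions from the divisor.* Let $P$ have multiplicity $k$ in $D$, and put $\lambda_0=\lambda(P)$. Then $\lambda-\lambda_0$ is a local coordinate at $P$. Expand a generator of $L$ as $\psi^\lambda=\sum_i(\lambda-\lambda_0)^i\psi_i$, with $\psi_i\in\mathcal S$. For every $\gamma\in\Lambda$,
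$$\psi^\lambda(z_0+\gamma)=\mu_\gamma\,\psi^\lambda(z_0)=O\big((\lambda-\lambda_0)^k\big).$$
So $\psi_0,\dots,\psi_{k-1}$ vanish on $z_0+\Lambda$. Their span is invariant under $\Lambda$, $A$ and $\bar A$, because each of these acts on $\psi^\lambda$ by a holomorphic scalar.

We have $(A-\lambda_0)\psi_i=\psi_{i-1}$, with $\psi_{-1}=0$. So these functions form a Jordan chain for $A$. Chains over the same $\lambda_0$ start from independent eigenvectors, since $\lambda_0$ is not exceptional. Thus all the chains together span a space $U_D$ of dimension $d$. Lemma 4(b) gives the second inequality.

*Solutions from the closing condition.* Let $\epsilon=\pm1$. Since $T_\gamma(\epsilon)=\mathrm{id}$, the derivative $T'_\gamma(\epsilon)\in\operatorname{End}\mathcal V_\epsilon$ is additive in $\gamma$. The lattice has two generators and $\mathcal V_\epsilon$ has dimension three. So there is $0\ne\psi^\epsilon\in\mathcal V_\epsilon$ with
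$$\big(T'_\gamma(\epsilon)\psi^\epsilon\big)(z_0)=0\quad\text{for all }\gamma\in\Lambda .$$
Extend $\psi^\epsilon$ to a holomorphic family $\psi^\lambda\in\mathcal V_\lambda$, and put $\theta^\epsilon=\partial_\lambda\psi^\lambda|_{\lambda=\epsilon}\in\mathcal S$. Then
$$\theta^\epsilon(\cdot+\gamma)=\theta^\epsilon+T'_\gamma(\epsilon)\psi^\epsilon,\qquad(A-\epsilon)\theta^\epsilon=\psi^\epsilon\ne0 .$$
It follows that
$$K=\mathcal V_1\oplus\mathcal V_{-1}\oplus\mathbb C\theta^{1}\oplus\mathbb C\theta^{-1}$$
has dimension eight and is invariant under $\Lambda$ and $A$. Each of its elements is constant on $z_0+\Lambda$. Hence
$$K_0=\{\psi\in K:\psi(z_0)=A\psi(z_0)=0\}$$
is $\Lambda$-invariant and has dimension at least six. Its elements satisfy $\psi=A\psi=0$ on all of $z_0+\Lambda$.

The eigenvalues of $A$ on $U_D$ differ from $\pm1$, so $U_D\cap K=0$. Lemma 4(a), applied to $U_D\oplus K_0$, gives the first inequality. ∎

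## 7. Minimal tori of area less than $8\pi$

**Lemma 8.** *If $\operatorname{Area}<8\pi$, then $V$ is invariant under a one-parameter group of translations.*

*Proof.* Proposition 7 gives $d\le2$ for generic $z_0$. By Lemma 6 and (9), $g_S$ is 0 or 2.

*Case $g_S=0$.* Then $\zeta$ is a global coordinate on $S$ with $\lambda=\zeta^3$. Since $\rho$ is an involution, $\rho(\zeta)=-1/\bar\zeta$. The function $\mu_\gamma(\zeta)e^{-\gamma\zeta+\bar\gamma/\zeta}$ is bounded near $\infty$ by Lemma 5, and near $0$ by the symmetry $\rho$. So it is constant.

Applying this to two generators of $\Lambda$ shows that $a+1/\zeta$ is constant. Hence $V_0=1$. Thus $V$ and $V^{-2}$ both have mean 1, and the equality case of Jensen's inequality gives $V\equiv1$.

*Case $g_S=2$.* By (9), $S/\sigma$ is elliptic. Its holomorphic differential pulls back to a differential with divisor $\infty_++\infty_-$. This divisor is therefore canonical. So there is a function $\kappa$ on $S$ with simple poles at $\infty_\pm$ and no other poles.

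For generic $z_0$ we have $d=g_S$. By Lemma 6,
$$\kappa=c_0+c_1f_1+c_2f_2,$$
where the $c_i$ are rational functions of $\lambda$ with no poles in $\mathbb C^*$. At each of $\infty_\pm$ the three terms have distinct orders modulo 3. So they cannot cancel, and each has order at least $-1$. This forces every $c_i$ to be regular at $0$ and $\infty$, hence independent of $\lambda$.

By (7), $c_1$ and $c_2$ are determined by the leading coefficients of $\kappa$ at its poles. They are nonzero and independent of $z_0$. Evaluating the identity at one fixed $P$ near $\infty_+$ shows that $c_0$ extends to a smooth function of $z_0\in\mathbb C$. Thus
$$\big(c_1\partial+c_2\bar\partial+c_0(z)\big)\psi=\kappa(P)\psi\qquad(\psi\in L_P).$$
Applying $\partial\bar\partial+V$ gives
$$(c_0)_{\bar z}\,\psi_z+(c_0)_z\,\psi_{\bar z}+\big((c_0)_{z\bar z}-c_1V_z-c_2V_{\bar z}\big)\psi=0 .$$
The 1-jets of these $\psi$ span $\mathbb C^3$ at every point. So $c_0$ is constant and $c_1V_z+c_2V_{\bar z}=0$. Since $V$ is real, it is annihilated by the real and imaginary parts of the vector field $c_1\partial+c_2\bar\partial$. At least one of these is nonzero. ∎

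**Lemma 9.** *If $V$ is nonconstant and invariant under a one-parameter group of translations, then $\operatorname{Area}>8\pi$.*

*Proof.* Rotate $z$ so that $V=V(x)$. Now $|Q|=1$, and (3) is unchanged. It has the first integral
$$V'^2=8\big(CV^2-V^3-\tfrac12\big),\qquad C>\tfrac32 .$$
Let $T$ be the least period of $V$. Then $V'$ has exactly two zeros per period. The lattice has a basis $i\ell,\ NT+iy_0$, with $\ell>0$ and $N$ a positive integer. So
$$\operatorname{Area}=2\ell N\int_0^TV\,dx .$$

*The period $\ell$.* The operator $\partial_y$ acts on the space $\mathcal V_1$ spanned by the components of $X$. Compute its matrix from (2), in the unitary frame at a point where $V'=0$. The matrix is skew-Hermitian with zero diagonal. Its entries above the diagonal have moduli $\sqrt V,\sqrt V,1/V$.

By periodicity its eigenvalues are $2\pi i\,w_j/\ell$, where the $w_j$ are integers with sum zero. Their squared moduli add up to $4V+2V^{-2}=4C$. Therefore
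$$\ell=\pi|w|/\sqrt C,\qquad|w|^2=\textstyle\sum w_j^2 .$$

The $w_j$ are distinct. Otherwise, subtracting the double eigenvalue would leave a skew-Hermitian matrix of rank at most one with constant diagonal. All its entries would have the same modulus. This gives $V=1$ at a critical point, and hence $V\equiv1$. Consequently either $\{w_j\}=\{-1,0,1\}$ or $|w|^2\ge8$.

*The area of one period.* Substituting $V=Cs$ gives
$$\int_0^TV\,dx=\sqrt{C/2}\;I,\qquad I=\int_{s_-}^{s_+}\frac{s\,ds}{\sqrt{s^2-s^3-c}} .$$
Here $c=1/(2C^3)\in(0,4/27)$, and $s_\pm$ are the positive roots of the radicand.

Put $s=\frac13+\frac23\cos(\frac\pi3+t)$, so that $s^2-s^3=\frac4{27}\cos^2\frac{3t}2$. Put $k^2=1-27c/4$, so that $0<k<1$. The range of $t$ is a symmetric interval $[-t_0,t_0]$. Keeping the even part of the integrand gives
$$I=\int_{-t_0}^{t_0}\frac{\cos\frac t2\,\cos\frac{3t}2\,dt}{\sqrt{k^2-\sin^2\frac{3t}2}}=\frac43\int_0^{\pi/2}\cos\Big(\frac{\arcsin(k\sin\theta)}3\Big)d\theta>\frac43\int_0^{\pi/2}\cos\frac\theta3\,d\theta=2 .$$
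Hence $\operatorname{Area}>2\sqrt2\,\pi|w|N$. This proves the lemma unless $\{w_j\}=\{-1,0,1\}$ and $N=1$.

*The remaining case.* Here some nonzero $\psi\in\mathcal V_1$ is independent of $y$. It is $T$-periodic because $N=1$. The functions $\psi$ and $\bar\psi$ are independent, since $\mathcal V_1\cap\mathcal V_{-1}=0$.

So $0$ is a double eigenvalue of $-d^2/dx^2-4V$ on $\mathbb R/T\mathbb Z$. The first eigenvalue is simple, so the third is at most $0$. The third eigenvalue of the strictly smaller operator
$$J=-\frac{d^2}{dx^2}-4V-8V^{-2}$$
is therefore negative.

But differentiating (3) gives $J(V'/V)=0$, and $V'/V$ has exactly two zeros per period. By the periodic Sturm oscillation theorem, $0$ is the second or third eigenvalue of $J$. This is a contradiction. ∎

## 8. Proofs of Theorem A and the Corollary

*Proof of Theorem A.* Here $E$ equals the area. By Lemma 1(a) the surface is embedded. Each component has area at least $4\pi$, so the surface is connected.

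It is also orientable. Indeed, on a minimal Legendrian surface $\det(X,e_1,e_2)^2$ is constant over all orthonormal tangent frames, and a choice of square root selects an orientation. By Theorem B the genus is 0 or 1.

In genus 0 the holomorphic cubic differential $Q\,dz^3$ vanishes. By (2) the surface is totally geodesic.

In genus 1, Lemmas 8 and 9 show that $V$ is constant, so $V\equiv1$ by (3). The map
$$z\mapsto3^{-1/2}\big(e^{\zeta z-\bar\zeta\bar z}\big)_{\zeta^3=1}$$
parametrizes $T_{\rm hex}$ and solves (2) with $V=1$ and $Q=-1$. By uniqueness for the frame equations, $X$ is a unitary image of it. ∎

*Proof of the Corollary.* Let $\mathbf C$ be a tangent cone at $x$. It is a special Lagrangian integral cone in $\mathbb C^3$ of density $\Theta<2$. By monotonicity, its density is less than 2 at every point.

At a point other than the vertex, a tangent cone of $\mathbf C$ splits as $\mathbb R\times\mathbf C'$, where $\mathbf C'$ is a special Lagrangian cone in $\mathbb C^2$. Such a cone is holomorphic for another complex structure. It is therefore a sum of planes and has integer density, which must be 1.

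By Allard's theorem [A], $\mathbf C$ is smooth with multiplicity one away from its vertex. Its link is a closed minimal Legendrian surface of area $4\pi\Theta<8\pi$. By Theorem A, $\mathbf C$ is a plane or a unitary image of the Harvey–Lawson cone.

In the first case Allard's theorem shows that $x$ is a smooth point. In the second we apply Simon's theorem [S]: a tangent cone of multiplicity one with smooth link is the unique tangent cone, and the current is a smooth graph over it in a punctured neighbourhood of $x$. ∎
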